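\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbI}{\mathbb I}
\newcommand{\Om}{\varOmega}
\newcommand{\GL}{\mathrm{GL}^+(3)}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\el}{\mathrm{el}}
\newcommand{\vi}{\mathrm{vi}}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\tr}{tr}
\newcommand{\STEP}[1]{\medskip\noindent\emph{#1}}

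\begin{document}

\noindent{\LARGE\bfseries Total compression and non-existence of weak\\[.25em]
solutions in Kelvin-Voigt rheology at large strains}
\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\emph{Abstract}: Frame-indifferent Kelvin-Voigt viscoelasticity at large strains has global weak solutions if the stored energy contains a second gradient. Whether the same holds for simple materials is a long-standing question. We show that, in general, it does not. In three dimensions, with or without inertia, and for every power-law blow-up of the energy at zero determinant, a smooth load can drive a ball from rest to total compression at its centre in finite time. The Piola stress is then not locally integrable. A weak-strong uniqueness theorem implies that no motion satisfies the energy inequality together with the weak momentum balance in its referential and spatial forms. This happens for a homogeneous isotropic energy with constant viscosity, and for the standard polyconvex energy with a strain-dependent linear viscosity. For a heterogeneous polyconvex energy with constant viscosity, the stress stays non-integrable at all later times.

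\bigskip\noindent
AMS Classification: 35A01, 35B44, 35Q74, 74B20, 74D10.

\section{Introduction}

In one space dimension, nonlinear viscoelasticity of rate type has a global theory that goes back to C.M.\ Dafermos \cite{Daf69}. It covers stored energies that blow up under total compression, and S.S.\ Antman and T.I.\ Seidman \cite{AnS96} showed that a suitably growing viscosity prevents total compression. In several dimensions, weak solutions for large data have been constructed for viscous stresses that are linear or strongly monotone in the velocity gradient \cite{FrD97,Tve08,KLST20}. Such stresses are not frame indifferent \cite{Ant98}. For frame-indifferent stresses one has solutions near equilibrium \cite{Pot82}, local solutions \cite{LeM13}, and measure-valued solutions \cite{Dem00}. Global existence for large data is among the open problems discussed by J.M.\ Ball \cite{Bal02}.

A.\ Mielke and T.\ Roub\'\i\v cek \cite{MiR20} obtained a global theory, including heat conduction, by adding a convex function $\mathscr H(\nabla^2y)$ to the stored energy; see also \cite{FrK18}. They allow any frame-indifferent $C^2$ energy that dominates $|F|^s+(\det F)^{-q}$ with $q$ large. Their theory has since been refined, and extended to inertia and to nonlinear viscosities \cite{BFK23,BKS24,ABFS24,Mac24}. All these results keep the second gradient; see \cite{BF26} for a recent account. One would like to know whether this term is only a technical device.

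We prove that it is not: \emph{the existence theorem of \cite{MiR20} is false for $\mathscr H=0$}. It stays false if one gives up the uniform lower bound on the determinant and asks only for a locally integrable stress. The failure cannot be attributed to any single one of nonconvexity, heterogeneity, or strain dependence of the viscosity, as the following three materials show.

\begin{center}
\begin{tabular}{l|ccc}
 & homogeneous, isotropic & polyconvex & constant viscosity\\\hline
Theorem \ref{thm:main}(i) & yes & no & yes\\
Theorem \ref{thm:main}(ii) & yes & yes & no\\
Theorem \ref{thm:persist} & no & yes & yes
\end{tabular}
\end{center}

The proofs rest on four points.

\begin{itemize}
\item[$(\alpha)$] Under compression by a factor $\lambda$ the energy grows like $\lambda^{-3q}$, but the Piola stress grows like $\lambda^{-3q-1}$. If $\lambda\sim|x|^m$ with $3/(3q{+}1)<m<1/q$, the energy is finite and the stress is not integrable.

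\item[$(\beta)$] The leading part of such a stress should be self-equilibrated. We take it from a radial null Lagrangian. On the maps $|x|^mx$ this Lagrangian is positive exactly when $m<1/q$, so it can be part of a coercive energy.

\item[$(\gamma)$] One singular motion does not yet exclude other solutions. We therefore prove weak-strong uniqueness, with no convexity assumption and no pointwise bounds on the weak solution. The test function is the Eulerian velocity of the smooth solution, evaluated at the position of the weak one.

\item[$(\delta)$] This uniqueness ends at the collapse. For the third material we go past it, because the collapsed state minimizes the loaded energy and the energy inequality then prevents any further motion.
\end{itemize}

Several ingredients have precedents. Fitting an integrand to a prescribed singular map is a standard device in regularity theory \cite{SvY00}. Ball and Mizel \cite{BaM85} found one-dimensional minimizers that violate the weak Euler-Lagrange equation, and the spatial weak form used below is the one derived for elastic minimizers in \cite{Bal02}. For singular equilibria of radially anisotropic bodies see \cite{AnN87}, for equilibria with vanishing Jacobian see \cite{BeY08}, and for field theory and symmetrization in radial elasticity see \cite{Siv86,SiS10}. The relative-energy method comes from \cite{Daf79}. Viscous compressible fluids can implode \cite{MRRS22}, but there inertia drives the singularity, whereas ours also forms in quasistatic motion.

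Section \ref{se:model} contains the model, the notion of solution, and the results. In Section \ref{se:aux} we prove weak-strong uniqueness and collect some facts on radial deformations. Section \ref{se:collapse} treats the homogeneous materials and Section \ref{se:persist} the heterogeneous one. Section \ref{se:limit} deals with the limit of vanishing second gradient and ends with remarks on what is not proved.

\section{Simple viscoelastic materials in the reference configuration}\label{se:model}

Let $\Om$ be the open unit ball of $\R^3$, $I=[0,2]$, and $Q=I\times\Om$. The collapse will take place at $(t,x)=(1,0)$. For a deformation $y$ we write $F=\nabla y$, $C=F^\top F$, and $J=\det F$. The letters $c$ and $K$ denote small and large positive constants, $a\simeq b$ means $cb\le a\le Kb$, and $\bbI$ is the identity on vectors or on matrices.

The stored energy is $\varphi(x,F)=\hat\varphi(x,C)$ and the dissipation rate is $\xi=\bbD(C)\dot C:\dot C$. Both are frame indifferent. The Piola stress is
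\begin{equation}
\sigma=2FS,\qquad S=S_\el+S_\vi,\qquad S_\el=\pl_C\hat\varphi(x,C),\qquad S_\vi=\bbD(C)\dot C .
\end{equation}
For a constant density $\varrho\ge0$ and a dead load $g\in L^2(Q;\R^3)$ we consider
\begin{equation}\label{system}
\varrho\ddot y=\DIV\sigma+g\ \text{ in }Q,\qquad y=x\ \text{ on }I\times\pl\Om,\qquad y(0)=y_0,\quad \varrho\dot y(0)=0 .
\end{equation}
The initial state $y_0$ is always a smooth diffeomorphism of $\overline\Om$ that fixes $\pl\Om$ pointwise. For $\varrho=0$ this is the mechanical problem of \cite{MiR20} with $\mathscr H=0$.

We fix $s\ge4$ and $q>0$ and call
\[
\varphi_0(F)=|F|^s+(\det F)^{-q}
\]
the \emph{standard energy}; cf.\ \cite[Example 2.4]{MiR20}. All our materials satisfy, for $x\in\overline\Om$ and $F\in\GL$,
\begin{subequations}\label{ass}
\begin{align}
&\hat\varphi\text{ is of class }C^3\text{ and }\varphi(x,F)\ge c\,\varphi_0(F),\label{ass-a}\\
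&|\pl_F\varphi(x,F)F^\top|\le K\varphi(x,F),\label{ass-b}\\
&\bbD\text{ is symmetric and locally Lipschitz, and }\ c\,\bbI\le\bbD(C)\le K|F|^{-4}\varphi(x,F)\,\bbI .\label{ass-c}
\end{align}
\end{subequations}
Here $\bbD$ is defined on the positive definite matrices. Since $\varphi\ge c(1+|F|^4)$, every constant positive definite $\bbD$ is allowed. Moreover $|\sigma F^\top|\le K(\varphi+\xi)$, so the Kirchhoff stress $\sigma F^\top$ is integrable whenever energy and dissipation are.

\begin{definition}[Spatial and weak solutions]\label{def}
A motion $y\in L^\infty(I;W^{1,s}(\Om;\R^3))\cap H^1(I;L^2(\Om;\R^3))$ is \emph{admissible} if $J>0$ a.e., $C\in H^1(I;L^2(\Om;\R^{3\times3}))$, $y=x$ on $\pl\Om$, $y(0)=y_0$, $C(0)=\nabla y_0^\top\nabla y_0$, and for a.e.\ $t\in I$
\begin{equation}\label{energy}
\int_\Om\Big(\frac\varrho2|\dot y|^2+\varphi(x,F)\Big)(t)\dd x+\int_0^t\!\!\int_\Om\xi\dd x\dd t'
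\le\int_\Om\varphi(x,\nabla y_0)\dd x+\int_0^t\!\!\int_\Om g\cdot\dot y\dd x\dd t' .
\end{equation}
An admissible motion is a \emph{spatial solution} of \eqref{system} if
\begin{equation}\label{weak}
\int_Q\big(\sigma:\nabla z-\varrho\dot y\cdot\dot z-g\cdot z\big)\dd x\dd t=0
\end{equation}
for all $z(t,x)=\phi(t,y(t,x))$, where $\phi\in C_c^\infty([0,2)\times\Om;\R^3)$ is extended by zero. It is a \emph{weak solution} if, in addition, $\sigma\in L^1_{\rm loc}([0,2)\times\Om)$ and \eqref{weak} holds for all $z\in C_c^\infty([0,2)\times\Om;\R^3)$.
\end{definition}

The two classes of test functions express the balance of momentum in the actual and in the reference configuration. For the first class, $\sigma:\nabla z=\sigma F^\top:\nabla\phi(t,y)$ is integrable by \eqref{ass}.

The referential identity implies the spatial one if $\nabla y$ is bounded, or if $\sigma\in L^1(I;L^{s/(s-1)}(\Om))$. Indeed, $y(t)$ is uniformly H\"older continuous, so $\phi(t,y)$ has compact support in $[0,2)\times\Om$, and it suffices to mollify this function. The solution class of \cite[Definition 2.1]{MiR20} has $\varrho=0$, bounded $F$ and $F^{-1}$, and $\nabla\dot y\in L^2(Q)$. For $\mathscr H=0$ one may then test with $\dot y$ and obtain \eqref{energy}. Hence that class is contained in ours.

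\begin{theorem}[Non-existence for homogeneous isotropic materials]\label{thm:main}
Let $s\ge4$, $q>0$, $\varrho\ge0$, and $y_0(x)=x$. In each of the following cases there are a homogeneous isotropic material satisfying \eqref{ass} and a load $g$, vanishing near $(1,0)$, for which \eqref{system} has no weak solution.
\begin{itemize}
\item[\rm(i)] A constant isotropic positive definite $\bbD$ and an integer $k\ge1$ are prescribed. The energy is of class $C^{k+2}$, satisfies $\varphi\simeq\varphi_0$, and equals $\varphi_0$ outside an arbitrarily small neighbourhood of $F=0$. The load is in $C^k(\overline Q)$.
\item[\rm(ii)] The energy is $\varphi_0$. The viscosity satisfies $\bbD(C)\simeq(1+|F|^{-\beta})\bbI$ for some $\beta\in(3q{+}3,3q{+}4)$. The load is in $C^\infty(\overline Q)$.
\end{itemize}
More precisely, every spatial solution coincides for $t<1$ with one smooth motion $\bar y$. It satisfies $\det\nabla\bar y(t,0)\to0$ as $t\uparrow1$, and its stress is not integrable in any neighbourhood of $(1,0)$.
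\end{theorem}

In (ii) the viscosity grows under compression, which is the feature that prevents total compression in one dimension \cite{AnS96}.

One might hope to avoid Theorem \ref{thm:main} by imposing the referential balance only at almost every time, with no integrability in time. The next result rules this out. Its loads have the regularity $W^{1,1}(I;L^2)$ used in \cite{MiR20}.

\begin{theorem}[Persistent collapse for a polyconvex material]\label{thm:persist}
Let $s\ge4$, $q>0$, and $3/(3q{+}1)<m<1/q$. There are an initial state $y_0$ and an energy $\varphi\in C^\infty(\overline\Om\times\GL)$, satisfying \eqref{ass-a}--\eqref{ass-b} and given by a strictly convex function of $(F,\det F)$, with the following property. For every constant positive definite $\bbD$ and every $\varrho\ge0$ there is $g\in C^1(I;L^2(\Om;\R^3))$ such that \eqref{system} has exactly one spatial solution. It is smooth for $t<1$, while
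\[
y(t,x)=|x|^mx\quad\text{ and }\quad\sigma(t,\cdot)\notin L^1_{\rm loc}(\Om)\qquad\text{for all }t\in[1,2].
\]
If $m>k$ for an integer $k\ge1$, which is possible when $q<1/k$, one can take $g\in C^k(\overline Q)$.
\end{theorem}

Total compression itself occurs even for the standard energy with a bounded viscosity.

\begin{proposition}[Bounded viscosity]\label{pr:bounded}
Let $\varphi=\varphi_0$, $\varrho\ge0$, and $y_0(x)=x$. There are an isotropic, locally Lipschitz viscosity $\bbD(C)\simeq\bbI$ and a load $g\in C^\infty(\overline Q)$, vanishing near $(1,0)$, such that every spatial solution is smooth for $t<1$ and satisfies $\det\nabla y(t,0)\to0$ as $t\uparrow1$.
\end{proposition}

These results carry over to thermoviscoelasticity. For the free energy $\varphi+c_{\rm v}\theta(1-\log\theta)$ and a temperature-independent viscosity, the mechanical equation of \cite{MiR20} with $\mathscr H=0$ is \eqref{system}. We can also say what happens to second-grade solutions when the regularization is removed.

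\begin{corollary}[Vanishing second gradient]\label{cor:limit}
Let $p>3$, $q>3p/(p{-}3)$, $s\ge2p$, $\varrho=0$, and take the data of Theorem \ref{thm:main}(i). For $\eta\in(0,1]$ let $y_\eta$ be a solution given by \cite[Corollary 2.3]{MiR20} for $\mathscr H(\nabla^2y)=\eta|\nabla^2y|^p$. Then, for every $t_1<1$,
\[
\|y_\eta-\bar y\|_{L^\infty(0,t_1;H^1(\Om))}\le K(t_1)\,\eta^{1/2}.
\]
As $\eta\to0$, we have $\min_{\overline Q}\det\nabla y_\eta\to0$ and $\int_Q|\pl_F\varphi(\nabla y_\eta)|\dd x\dd t\to\infty$.
\end{corollary}

\begin{example}[A polynomial collapse]\label{ex:poly}
Let $q=1/3$ and $y=\lambda x$ with $\lambda=(1-t)^2+|x|^2$. The energy behaves like $\int_\Om\lambda^{-1}\dd x$ and stays bounded. The $L^1$ norm of the stress behaves like $\int_\Om\lambda^{-2}\dd x\simeq(1-t)^{-1}$, which is not integrable in time. For constant $\bbD$, the viscous and inertial forces are polynomials and can be put into the load. Remark \ref{rem:poly} supplies an energy whose stress is self-equilibrated near the collapse.
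\end{example}

\section{Some auxiliary results}\label{se:aux}

\subsection{Weak-strong uniqueness}

We use the rigidity estimate of \cite[Theorem 3.1]{FJM02}: for each $f\in H^1(\Om;\R^3)$ there is $O\in\mathrm{SO}(3)$ with $\|\nabla f-O\|_{L^2}\le K\|\operatorname{dist}(\nabla f,\mathrm{SO}(3))\|_{L^2}$, where $K$ depends only on $\Om$.

\begin{proposition}[Weak-strong uniqueness]\label{pr:ws}
Assume \eqref{ass} and let $t_1<2$. Let $\bar y\in C^\infty([0,t_1]\times\overline\Om;\R^3)$ solve \eqref{system} with a stress $\bar\sigma$ of class $C^2$. Suppose that each $\bar y(t)$ is a diffeomorphism of $\overline\Om$ and that $\dot{\bar y}=0$ near $[0,t_1]\times\pl\Om$. Then every spatial solution $y$ equals $\bar y$ on $[0,t_1]$.
\end{proposition}

\begin{proof}
Quantities belonging to $\bar y$ carry a bar, and $\iint$ denotes integration over $(0,t)\times\Om$. Define the Eulerian velocity $v$ by $v(t,\bar y(t,x))=\dot{\bar y}(t,x)$ and extend it by zero. Put
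\[
u=y-\bar y,\quad G=\nabla u,\quad w=v(t,y),\quad H=F^\top\nabla w+\nabla w^\top F,\quad X=\dot C-H .
\]
Then $\nabla w=\nabla v(t,y)F$ and $\sigma:\nabla w=S:H$. Since $s\ge4$, we have $X\in L^2$.

\STEP{Step 1: The distance.}
Let $r_0$ be half the minimum over $[0,t_1]\times\overline\Om$ of the least eigenvalue of $\bar C$. Call $(t,x)$ \emph{near} if $|C-\bar C|\le r_0$, and \emph{far} otherwise. Set
\[
e=|C-\bar C|^2+\varphi(x,F)\mathbf 1_{\rm far},\qquad
b=\hat\varphi(x,C)-\hat\varphi(x,\bar C)-\bar S_\el:(C-\bar C).
\]
We have $b\ge-K|C-\bar C|^2$ on the near set and $b\ge\varphi-K|C-\bar C|^2$ on the far set. Hence
\begin{equation}\label{e-b}
e\le b+K|C-\bar C|^2 .
\end{equation}

The map $f=y(t)\circ\bar y(t)^{-1}$ has positive Jacobian, so $\operatorname{dist}(\nabla f,\mathrm{SO}(3))\le|\nabla f^\top\nabla f-\bbI|$. It is the identity on $\pl\Om$, so $\nabla f$ has mean $\bbI$, and $\bbI$ is the best constant approximation of $\nabla f$ in $L^2$. Rigidity and Poincar\'e's inequality now give a nonlinear Korn inequality, cf.\ \cite{CiM15}:
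\begin{equation}\label{korn}
\|u(t)\|_{H^1}\le K\|C(t)-\bar C(t)\|_{L^2}\qquad\text{for a.e.\ }t .
\end{equation}
Thus $\tilde e:=e+|u|^2+|G|^2$ satisfies $\int_\Om\tilde e\le K\int_\Om e$.

The field $G$ is bounded on the near set, and $|G|^4\le K\varphi$ on the far set. Using $\dot{\bar F}=\nabla v(t,\bar y)\bar F$ and $\dot w=\pl_tv(t,y)+\nabla v(t,y)\dot y$, we obtain
\begin{equation}\label{small}
|\nabla w-\dot{\bar F}|^2+|H-\dot{\bar C}|^2\le K\tilde e,\qquad
|\dot w-\ddot{\bar y}|\le K\big(|u|+|\dot y-w|\big).
\end{equation}

\STEP{Step 2: The relative energy inequality.}
We use \eqref{weak} with $\phi$ equal to $v$ times a cut-off tending to $\mathbf 1_{[0,t]}$, and subtract the result from \eqref{energy}. Adding $\int_\Om\frac\varrho2|w(t)|^2=\iint\varrho w\cdot\dot w$, we find for a.e.\ $t$
\begin{equation}\label{rel1}
\int_\Om\frac\varrho2|\dot y-w|^2(t)+\Big[\int_\Om\varphi\Big]_0^t+\iint\big(S_\vi:X-S_\el:H\big)
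\le\iint(g-\varrho\dot w)\cdot(\dot y-w).
\end{equation}
We insert $g=\varrho\ddot{\bar y}-\DIV\bar\sigma$ and $\dot y-w=\dot u-(w-\dot{\bar y})$. Since $\bar\sigma:G=\bar S:(C-\bar C-G^\top G)$, integration by parts in space and time gives
\begin{align*}
-\iint\DIV\bar\sigma\cdot\dot u&=\int_\Om(\bar\sigma:G)(t)-\iint\dot{\bar\sigma}:G\\
&=-\int_\Om(\bar S:G^\top G)(t)+\iint\big(\bar S:(\dot C-\dot{\bar C})+\dot{\bar S}:G^\top G-2G\bar S:\dot{\bar F}\big),\\
\iint\DIV\bar\sigma\cdot(w-\dot{\bar y})&=\iint\big(2G\bar S:\nabla w-\bar S:(H-\dot{\bar C})\big).
\end{align*}
No time derivative of $F$ is needed here. By the definition of $b$,
\[
\Big[\int_\Om\varphi\Big]_0^t=\int_\Om b(t)+\iint\big(\bar S_\el:\dot C+\dot{\bar S}_\el:(C-\bar C)\big).
\]
With these three identities, \eqref{rel1} becomes
\begin{equation}\label{rel2}
\int_\Om\Big(\frac\varrho2|\dot y-w|^2+b\Big)(t)+\iint(S_\vi-\bar S_\vi):X
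\le-\int_\Om(\bar S:G^\top G)(t)+\iint(r_1+r_2),
\end{equation}
where
\begin{align*}
r_1&=\varrho(\ddot{\bar y}-\dot w)\cdot(\dot y-w)+\dot{\bar S}:G^\top G+2G\bar S:(\nabla w-\dot{\bar F}),\\
r_2&=(S_\el-\bar S_\el):H-\dot{\bar S}_\el:(C-\bar C).
\end{align*}

\STEP{Step 3: Estimate of the remainders.}
By \eqref{small}, $|r_1|\le K(\varrho|\dot y-w|^2+\tilde e)$. On the near set, $|r_2|\le K\tilde e$ follows from Taylor's formula, \eqref{small}, and $\dot{\bar S}_\el=\pl_C^2\hat\varphi(x,\bar C)\dot{\bar C}$. On the far set, $S_\el:H=\pl_F\varphi F^\top:\nabla v(t,y)$, so \eqref{ass-b} gives $|r_2|\le K\varphi\le K\tilde e$.

For the viscous term put $Z=\bbD(C)H-\bar S_\vi$. Then
\[
(S_\vi-\bar S_\vi):X=\bbD(C)X:X+Z:X\ge c|X|^2-\tfrac12\bbD(C)^{-1}Z:Z .
\]
On the near set $|Z|^2\le K\tilde e$. On the far set $\bbD(C)^{-1}Z:Z\le2\bbD(C)H:H+K\le K\varphi$ by \eqref{ass-c}.

Let $\mathcal E(t)=\int_\Om(\frac\varrho2|\dot y-w|^2+e)\dd x$, which is essentially bounded by \eqref{energy}. Combining these estimates with \eqref{e-b}, \eqref{korn}, and \eqref{rel2} yields
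\begin{equation}\label{rel3}
\mathcal E(t)+c\iint|X|^2\le K\|C(t)-\bar C(t)\|_{L^2}^2+K\int_0^t\mathcal E .
\end{equation}
Finally, for every $\eps>0$,
\[
\|C(t)-\bar C(t)\|_{L^2}^2=2\iint(C-\bar C):(X+H-\dot{\bar C})\le\eps\iint|X|^2+K_\eps\int_0^t\mathcal E .
\]
For small $\eps$, Gronwall's lemma gives $\mathcal E=0$. Hence $y=\bar y$ by \eqref{korn}.
\end{proof}

\subsection{Radial deformations and a null Lagrangian}

Write $R=|x|$, $\hat x=x/R$, and $[a_1,a_2]:=a_1\,\hat x\otimes\hat x+a_2(\bbI-\hat x\otimes\hat x)$. A radial map $y=\lambda(R)x$ has
\[
F=[\lambda_1,\lambda],\qquad\lambda_1=\lambda+R\pl_R\lambda,\qquad\kappa:=\lambda_1/\lambda,\qquad J=\lambda^3\kappa .
\]
For a radial stress field,
\begin{equation}\label{div}
\DIV[\sigma_1,\sigma_2]=\big(R\pl_R\sigma_1+2(\sigma_1-\sigma_2)\big)\hat x/R .
\end{equation}
Suppose that an energy is invariant under $F\mapsto OFO^\top$ for all orthogonal $O$ fixing $\hat x$, and let $\varPhi(\lambda_1,\lambda)$ be its restriction to the matrices $[\lambda_1,\lambda]$. At such a matrix its stress commutes with all these $O$, and therefore equals
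\begin{equation}\label{radstress}
[\pl_{\lambda_1}\varPhi,\tfrac12\pl_\lambda\varPhi].
\end{equation}

\begin{lemma}[Radial null Lagrangian]\label{le:null}
Let
\[
N(\lambda_1,\lambda)=\lambda^{-3q}(1+q-q\kappa)=J^{-q}\nu(\kappa),\qquad\nu(\kappa)=\kappa^q(1+q-q\kappa).
\]
Then $N>0$ for $\kappa<1+1/q$, and the stress \eqref{radstress} of $N$ is
\begin{equation}\label{sigma0}
\sigma^0=q\lambda^{-3q-1}\big[-1,\;-1+\tfrac12(3q+1)(\kappa-1)\big].
\end{equation}
Along every radial map that is smooth for $R>0$ and has $\lambda,\lambda_1>0$, we have $3R^2N=\pl_R(R^3\lambda^{-3q})$ and $\DIV\sigma^0=0$ for $R>0$.
\end{lemma}

\begin{proof}
Differentiate, using $R\pl_R\lambda=(\kappa-1)\lambda$. In particular,
\[
R\pl_R\sigma^0_1=q(3q+1)(\kappa-1)\lambda^{-3q-1}=2(\sigma^0_2-\sigma^0_1).\qedhere
\]
\end{proof}

\begin{lemma}[Isotropic extension]\label{le:ext}
Let $1\le k\le\infty$, and let $f\in C^k([0,a])$ be analytic near $0$ with $f'(0)=0$. There is a frame-indifferent isotropic function $\mathsf Ef\in C^k(\GL)$ such that $\mathsf Ef$ and $\pl_F(\mathsf Ef)F^\top$ are bounded, and $\mathsf Ef([\lambda_1,\lambda])=f(\log\kappa)$ whenever $0\le\log\kappa\le a$.
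\end{lemma}

\begin{proof}
Let $E$ be the traceless part of $\frac12\log C$, and put $i_2=\frac32\tr E^2$ and $i_3=\frac92\tr E^3$. These smooth invariants equal $(\log\kappa)^2$ and $(\log\kappa)^3$ at $[\lambda_1,\lambda]$. Near $0$ we can write $f(r)=f_0(r^2)+r^3f_1(r^2)$ with analytic $f_0,f_1$. Extend $f$ to a compactly supported $C^k$ function on $[0,\infty)$. Take $f_0(i_2)+i_3f_1(i_2)$ for small $i_2$ and $f(\sqrt{i_2})$ elsewhere, and join the two by a cut-off in $i_2$. The result is invariant under dilations and has compact support modulo dilations, which gives the bounds.
\end{proof}

\section{Collapse of homogeneous isotropic materials}\label{se:collapse}

We first write down a self-similar motion and then fit the materials to it. Let
\begin{equation}\label{par1}
0<m<1/q,\qquad 0<n<\min\{1,\,3(1-qm)\}.
\end{equation}
For $t\le1$ and $(t,x)\ne(1,0)$ define $h>0$ and $\tau\in[0,1]$ by
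\begin{equation}\label{h}
\frac{|x|^2}{h^2}+\frac{1-t}{h^n}=1,\qquad\tau=\frac{|x|^2}{h^2}.
\end{equation}
Both functions are analytic. We have $h\ge\max\{R,(1-t)^{1/n}\}$, and $h\to0$ as $(t,x)\to(1,0)$. The \emph{self-similar motion} is
\begin{equation}\label{motion}
y=\lambda x,\qquad\lambda=h^m\mathrm e^{-a\tau},\qquad a=m\Big(\frac1n-\frac12\Big).
\end{equation}
Put $d(\tau)=2\tau+n(1-\tau)$ and $\gamma(\tau)=2n\tau(1-\tau)/d(\tau)$. Differentiating \eqref{h} gives
\[
R\pl_R\log h=\frac{2\tau}d,\qquad R\pl_R\tau=\gamma,\qquad
\pl_t\log h=-\frac{h^{-n}}d,\qquad\dot\tau=\frac{2\tau}d\,h^{-n}.
\]
By the choice of $a$ it follows that
\begin{equation}\label{kin}
R\pl_R\lambda=m\tau\lambda,\qquad\kappa=1+m\tau,\qquad\dot\lambda=-\frac mn\,h^{-n}\lambda .
\end{equation}
Hence $|F|\simeq\lambda\simeq h^m$, $|\dot F|\simeq\lambda h^{-n}$, and $|\dot C|\simeq\lambda^2h^{-n}$. Also, $R^2\ddot\lambda$ equals $\lambda h^{2-2n}\tau$ times an analytic function of $\tau$. Since $N=\lambda^{-3q}(1-qm\tau)$ and $2\tau\le d$, condition \eqref{par1} gives
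\begin{equation}\label{power}
\sigma^0:\dot F=\dot N\ge qm\Big(\frac3n(1-qm)-1\Big)\lambda^{-3q}h^{-n}\ge c\,\lambda^{-3q}h^{-n}.
\end{equation}

For Theorem \ref{thm:main} we also require
\begin{equation}\label{par2}
m(3q+1)\ge3+n .
\end{equation}
Both \eqref{par1} and \eqref{par2} hold if $3/(3q{+}1)<m<1/q$ and $n$ is small. Together they imply $n<m$. On the set $\{\tau\ge\frac12\}$ we have $h\simeq R$, and for fixed $R$ this set is a time interval of length $\frac12(\sqrt2R)^n$. Thus, for every neighbourhood $U$ of $(1,0)$, there is $R_0>0$ with
\begin{equation}\label{infinite}
\int_{U\cap\{t<1\}}|\sigma^0|\dd x\dd t\ge c\int_0^{R_0}R^{2+n-m(3q+1)}\dd R=\infty .
\end{equation}

Next we adjust the initial and boundary values. Let $\ell_0=\mathrm e^{-a}/4$. Choose a smooth nondecreasing $\varTheta$ with $\varTheta(\ell)=\ell$ for $\ell\le\ell_0$ and $\varTheta(\ell)=1$ for $\ell\ge2\ell_0$, and set
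\begin{equation}\label{ybar}
\bar y(t,x)=\varTheta(\lambda(t,x))\,x\qquad\text{on }([0,1]\times\overline\Om)\setminus\{(1,0)\}.
\end{equation}
This motion is smooth. It equals $x$ near $t=0$ and near $\pl\Om$. Since $\pl_R\lambda\ge0$, each $\bar y(t)$ with $t<1$ is a diffeomorphism of $\overline\Om$. Wherever $|\nabla\bar y|<\ell_0$, it coincides with \eqref{motion} and $h\le1$. For $t$ close to $1$ we have $\det\nabla\bar y(t,0)=(1-t)^{3m/n}$.

Below, $\chi=\chi_0(|F|/\eps)$, where $2\eps<\ell_0$ and $\chi_0$ is a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{proposition}[Fitting the energy]\label{pr:energy}
Let $\bbD$ be constant, isotropic, and positive definite. Assume \eqref{par1}, \eqref{par2}, and $n\le3/(k+1)$. There is an energy $\varphi$ as in Theorem \ref{thm:main}(i) such that, near $(1,0)$, the stress $\bar\sigma$ of $\bar y$ satisfies $\DIV\bar\sigma=\varrho\ddot{\bar y}$ and $\bar\sigma-\sigma^0$ is bounded.
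\end{proposition}

\begin{proof}
We correct $N$ by two terms that balance the viscous and the inertial force.

\STEP{Step 1: The forces.}
By \eqref{kin}, the viscous stress of \eqref{motion} has the form $\lambda^3h^{-n}[p_1(\tau),p_2(\tau)]$, where $p_1,p_2$ are analytic on $[0,1]$ and $p_1(0)=p_2(0)$. It is bounded for $h\le1$. Using \eqref{div} and $h=(\lambda\mathrm e^{a\tau})^{1/m}$, we get
\[
R\,\hat x\cdot\big(\varrho\ddot y-\DIV(2F\bbD\dot C)\big)=\sum_{i=1}^2\lambda^{j_i-1}s_i(\tau),\qquad
j_1=4-\frac nm,\quad j_2=2+\frac{2-2n}m .
\]
Here $j_i>1$, and $s_i$ is analytic on $[0,1]$ with $s_i(0)=0$.

\STEP{Step 2: The corrections.}
On the sector $1\le\kappa\le1+m$ consider $\varPhi=\lambda^j\omega(\tau)$, where $\tau=(\kappa-1)/m$. By \eqref{radstress}, its stress has the components
\[
\sigma_1=\frac{\lambda^{j-1}}m\,\omega',\qquad2\sigma_2=\frac{\lambda^{j-1}}m\big(jm\,\omega-(1+m\tau)\omega'\big).
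\]
By \eqref{div} and \eqref{kin}, this stress balances the $i$-th force if $j=j_i$ and
\begin{equation}\label{ode}
\gamma(\tau)\omega''+(3+jm\tau)\omega'-jm\,\omega=m\,s_i(\tau)\qquad\text{on }[0,1].
\end{equation}
The only singular points of \eqref{ode} are $0$ and $1$. Both are regular singular, with $\gamma'(0)=2$ and $\gamma'(1)=-n$.

The Frobenius exponents at $0$ are $0$ and $-\frac12$. Hence there is a solution $\omega_i$ that is analytic on $[0,1)$. Since $s_i(0)=0$, it satisfies
\begin{equation}\label{compat}
3\omega_i'(0)=j_im\,\omega_i(0).
\end{equation}
The exponents at $1$ are $0$ and $r=1+(3+jm)/n>k+2$. Near $1$, every solution is therefore a combination of $1$, $(1-\tau)^r$, and $(1-\tau)^r\log(1-\tau)$ with analytic coefficients. Thus $\omega_i\in C^{k+2}([0,1])$.

\STEP{Step 3: The energy.}
Define $f_0,f_1,f_2$ on $[0,\log(1+m)]$ by
\[
N=J^{-q}\exp f_0(\log\kappa),\qquad\lambda^{j_i}\omega_i(\tau)=J^{j_i/3}f_i(\log\kappa).
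\]
The first definition makes sense because $m<1/q$. All three functions have zero derivative at $0$, by $\nu'(1)=0$ and \eqref{compat}. With Lemma \ref{le:ext} we set
\begin{equation}\label{phiA}
\varphi=\chi\Big(J^{-q}\exp\mathsf Ef_0+\sum_{i=1}^2J^{j_i/3}\,\mathsf Ef_i\Big)+(1-\chi)\varphi_0 .
\end{equation}
For small $\eps$, the bracket is comparable to $J^{-q}$, and hence to $\varphi_0$, on $\{|F|\le2\eps\}$. So $\varphi\simeq\varphi_0$. Condition \eqref{ass-b} follows from Lemma \ref{le:ext} and the boundedness of $\pl_F\chi F^\top$.

For $|F|<\eps$, the restriction of $\varphi$ to the sector is $N+\sum_i\lambda^{j_i}\omega_i$. The two corrections have bounded stresses because $j_i>1$. The assertion now follows from Step 2 and $\DIV\sigma^0=0$.
\end{proof}

\begin{proposition}[Fitting the viscosity]\label{pr:visc}
Let $\varphi=\varphi_0$. Assume \eqref{par1} and $\beta:=3q+4-n/m\ge0$. There are $\varLambda>0$ and an isotropic viscosity $\bbD\simeq(1+|F|^{-\beta})\bbI$ satisfying \eqref{ass-c} with the following properties. The stress $\bar\sigma$ of $\bar y$ is smooth away from $(1,0)$. Near $(1,0)$ it satisfies $\DIV\bar\sigma=\varrho\ddot{\bar y}$, and $\bar\sigma-\varLambda\sigma^0$ is bounded.
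\end{proposition}

\begin{proof}
We work along \eqref{motion} on the set $\{h\le1\}$.

\STEP{Step 1: The required viscous stress.}
The field $\sigma^{\rm in}=[0,-\frac\varrho2R^2\ddot\lambda]$ is bounded, and $\DIV\sigma^{\rm in}=\varrho\ddot y$ by \eqref{div}. We want the total stress to be $\varLambda\sigma^0+\sigma^{\rm in}$. This means that $S_\vi$ must equal the symmetric matrix
\[
S_*=\tfrac12F^{-1}\big(\varLambda\sigma^0+\sigma^{\rm in}-\pl_F\varphi_0(F)\big).
\]
We have $|\sigma^{\rm in}|+|\pl_F\varphi_0|\le K\lambda^{-3q-1}$. By \eqref{power}, we can fix $\varLambda$ so large that $S_*:\dot C\ge c\lambda^{-3q}h^{-n}$. Also $|S_*|\le K\lambda^{-3q-2}$. The normalized matrices $Y=\dot C/|\dot C|$ and $Z=|F|^\beta S_*/|\dot C|$ therefore satisfy $|Z|\le K$ and $Z:Y\ge c$. Put
\[
\bbD_1=\frac{Z\otimes Z}{Z:Y}+\bbI-Y\otimes Y .
\]
Then $|F|^{-\beta}\bbD_1\dot C=S_*$. The tensor $\bbD_1$ is positive definite, and $(Y,Z)$ ranges in a compact set on which $Z:Y\ge c$. Hence $c\,\bbI\le\bbD_1\le K\bbI$.

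\STEP{Step 2: $\bbD_1$ is a function of $C$.}
The matrices $S_*$ and $\dot C$ are combinations of $\bbI$ and $\tau\,\hat x\otimes\hat x=x\otimes x/h^2$, with coefficients that are smooth in $(h,\tau)$. In particular they are smooth in $(t,x)$. The numbers $\lambda^2$ and $\lambda_1^2$ are the least and the greatest eigenvalue of $C$, and they determine $(h,\tau)$ smoothly. Moreover,
\[
\tau\,\hat x\otimes\hat x=\frac{C-\lambda^2\bbI}{\lambda^2m(2+m\tau)} .
\]
So $\bbD_1$ is a locally Lipschitz, $\mathrm O(3)$-equivariant function of $C$. It is defined on the set of values taken by $C$, which is relatively closed in the positive definite matrices.

\STEP{Step 3: Extension.}
Extend $\bbD_1$ componentwise to a locally Lipschitz function on all positive definite matrices. Project its values onto the convex set of symmetric tensors between $c\,\bbI$ and $K\bbI$, and average over $\mathrm O(3)$. These operations do not change $\bbD_1$ on its original domain. Finally set
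\[
\bbD=\chi|F|^{-\beta}\bbD_1+(1-\chi)\bbI .
\]
For $|F|\le1$ we have $|F|^{4-\beta}\le|F|^{-3q}\le J^{-q}$, so \eqref{ass-c} holds. Along $\bar y$ we get $S_\vi=\chi S_*+(1-\chi)\dot C$, which is smooth and equals $S_*$ near $(1,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Proposition \ref{pr:bounded}]
For the theorem, fix $m\in(3/(3q{+}1),1/q)$ and take $n$ small. Use Proposition \ref{pr:energy} in case (i) and Proposition \ref{pr:visc} in case (ii). Define
\[
g=\varrho\ddot{\bar y}-\DIV\bar\sigma\qquad\text{for }t\le1 .
\]
This load vanishes near $(1,0)$ and has the stated regularity on $[0,1]\times\overline\Om$. Extend it to $\overline Q$ with the same properties. By Proposition \ref{pr:ws}, every spatial solution equals $\bar y$ on $[0,t_1]$ for each $t_1<1$. By \eqref{infinite}, its stress is not integrable near $(1,0)$. So it is not a weak solution.

For Proposition \ref{pr:bounded}, take $n=m(3q+4)$ with $m$ so small that \eqref{par1} holds. Then $\beta=0$ in Proposition \ref{pr:visc}, and we define $g$ and apply Proposition \ref{pr:ws} as before.
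\end{proof}

\begin{remark}[The polynomial collapse]\label{rem:poly}
The motion of Example \ref{ex:poly} has $1\le\kappa\le3<1+1/q$. Take \eqref{phiA} with $m=2$ and without the two corrections, and cut the motion off as in \eqref{ybar}. Near $(1,0)$ the elastic stress is $\sigma^0$, so the load is a polynomial there. For $q=1/3$ we thus obtain one homogeneous isotropic $C^\infty$ energy for which existence fails, with a $C^\infty$ load, for every constant positive definite $\bbD$ and every $\varrho\ge0$.
\end{remark}

\section{Persistent collapse of a polyconvex material}\label{se:persist}

This section proves Theorem \ref{thm:persist}. We build a polyconvex energy that lies above $N$ and touches it along a family of radial maps. For a general $F\in\GL$ and $x\ne0$ put
\[
A=|(\Cof F)\hat x|,\qquad\kappa=JA^{-3/2}.
\]
For $F=[\lambda_1,\lambda]$ this gives $A=\lambda^2$ and $\kappa=\lambda_1/\lambda$, as before.

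\begin{proposition}[The energy]\label{pr:poly}
Let $0<m<1/q$. There are a smooth function $\varPsi(R,A,J)\ge cJ^{-q}$ on $(0,\infty)^3$ and a smooth nonincreasing function $U:(0,\infty)\to[0,1/q)$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\varPsi$ is convex in $(A,J)$ and nondecreasing in $A$. The energy $\varphi=|F|^s+\varPsi$ extends smoothly to $x=0$, satisfies \eqref{ass-a}--\eqref{ass-b}, and is strictly polyconvex in the sense of Theorem \ref{thm:persist}, up to the convex dependence on $\Cof F$ through $A$.
\item[\rm(b)] $\varPsi\ge J^{-q}\nu(\kappa)$, with equality if $A=\lambda^2$ and $\kappa=1+U(\lambda/R^m)$.
\item[\rm(c)] $U(1)=m$, $U'(1)<0$, and $U$ vanishes for large arguments.
\end{itemize}
\end{proposition}

Precisely, the convexity asserted in (a) and in Theorem \ref{thm:persist} is the following: $\varphi$ is the sum of a strictly convex function of $(F,\det F)$ and a convex function of $(\Cof F,\det F)$. In particular it is polyconvex.

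\begin{proof}
Fix $m'\in(m,1/q)$ and put $\mu=\nu(1+m')/4>0$. Let $\omega$ be the convolution of $r\mapsto(r-\mu)_+$ with an even nonnegative mollifier supported in $[-\mu/2,\mu/2]$. It is convex, vanishes for $r\le\mu/2$, and satisfies $0\le r\omega'-\omega\le\mu$. Choose $\alpha>2(q+1)$ so large that $q(1+q)(1+m')^qm'\le\alpha\mu$.

\STEP{Step 1: A family of functions touching $\nu$.}
For $w\ge0$ let
\[
\psi(w)=\max_{\kappa>0}\big(\nu(\kappa)-\omega(w\kappa^{-\alpha})\big).
\]
The maximized function is increasing for $\kappa<1$. Its critical points solve
\begin{equation}\label{crit}
q(1+q)\kappa^q(\kappa-1)=\alpha\,r\omega'(r),\qquad r=w\kappa^{-\alpha}.
\end{equation}
For $\kappa\ge1$ the left-hand side has a positive derivative in $\kappa$, and the right-hand side is nonincreasing in $\kappa$. Hence there is a unique maximizer $\hat\kappa(w)\ge1$, and $\hat\kappa$ and $\psi$ are smooth. We have $\hat\kappa=\psi=1$ for $w\le\mu/2$. Moreover, $\hat\kappa'>0$ wherever $\hat\kappa>1$, and $\hat\kappa\to\infty$ as $w\to\infty$.

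Define $w_0<w_1$ by $\hat\kappa(w_0)=1+m$ and $\hat\kappa(w_1)=1+m'$. For $w\le w_1$, equation \eqref{crit} gives $\omega(r)\le r\omega'(r)\le\mu$ at the maximizer. Since $\nu$ decreases on $[1,\infty)$, it follows that $\psi\ge3\mu$ on $[0,w_1]$.

\STEP{Step 2: Slow variation of $w$.}
For a small $\eps>0$ put
\[
w=w(R,J)=\frac{w_1}{1+\big(\frac{w_1}{w_0}-1\big)\big(\frac J{(1+m)R^{3m}}\big)^\eps},\qquad
\varPsi=J^{-q}\big(\psi(w)+\omega(w\kappa^{-\alpha})\big).
\]
By the definition of $\psi$, we have $\varPsi\ge J^{-q}\nu(\kappa)$, with equality if $\kappa=\hat\kappa(w)$.

The number $\hat\kappa(w)$ is a nonincreasing function of $j=J/R^{3m}$. It equals $1+m$ at $j=1+m$, has a negative derivative there, and equals $1$ for large $j$. Hence $j\mapsto\ell=(j/\hat\kappa(w))^{1/3}$ is a diffeomorphism of $(0,\infty)$. Setting $U(\ell)=\hat\kappa(w)-1$ gives (b) and (c).

\STEP{Step 3: Convexity and regularity.}
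Let $M(a_1,a_2)=a_1(\mu+\omega(a_2/a_1))$. This function is convex, positively $1$-homogeneous, and nondecreasing in both arguments. With $\alpha'=3\alpha/2$ we can write
\[
\varPsi=J^{-q}(\psi(w)-\mu)+M(J^{-q},B),\qquad
B=A^{\alpha'}D^{1-\alpha'},\qquad D=\big(J^{q+\alpha}/w\big)^{1/(\alpha'-1)} .
\]
We have $|(J\pl_J)^i\log w|\le K\eps$ for $i=1,2$, and $0<(q+\alpha)/(\alpha'-1)<1$. So for small $\eps$ the first term of $\varPsi$ is strictly convex in $J$, and $D$ is concave in $J$. The function $A^{\alpha'}D^{1-\alpha'}$ is convex in $(A,D)$, increasing in $A$, and decreasing in $D$. Hence $B$ and $M(J^{-q},B)$ are convex in $(A,J)$ and nondecreasing in $A$. Since $A$ is convex in $\Cof F$, the convexity assertions follow.

For $F$ in a compact subset of $\GL$ and $R$ small, both $w$ and $w\kappa^{-\alpha}$ are less than $\mu/2$. Then $\varphi=\varphi_0$, so $\varphi$ is smooth at $x=0$. Finally, $|\pl_FBF^\top|\le KB$, and Euler's identity for $M$ gives \eqref{ass-b}.
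\end{proof}

Let $y_*(x)=|x|^mx$ and $g_*=-\DIV\big(s|\nabla y_*|^{s-2}\nabla y_*\big)$. The field in brackets belongs to $H^1(\Om)$, so $g_*\in L^2(\Om;\R^3)$.

\begin{lemma}[Minimality of the collapsed state]\label{le:min}
The map $y_*$ is the unique minimizer of $\int_\Om(\varphi(x,\nabla y)-g_*\cdot y)\dd x$ among all $y\in W^{1,s}(\Om;\R^3)$ with $J>0$ a.e.\ and $y=x$ on $\pl\Om$.
\end{lemma}

\begin{proof}
By strict convexity, $y_*$ is the unique minimizer of $\int_\Om(|\nabla y|^s-g_*\cdot y)\dd x$. By Proposition \ref{pr:poly}(b,c) and Lemma \ref{le:null}, it has $\int_\Om\varPsi=4\pi/3$. It remains to show that $\int_\Om\varPsi\ge4\pi/3$ for every competitor of finite energy.

Let $\lambda(R)^3$ be the mean of $J$ over the ball $B_R$. Let $\langle J\rangle$ and $\langle A\rangle$ be the means over $\pl B_R$. Then $\lambda(1)=1$ and $\pl_R(R^3\lambda^3)=3R^2\langle J\rangle$. The isoperimetric inequality for parametrized surfaces \cite{Rad47} states that
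\[
36\pi\Big(\int_{B_R}\det\nabla y\dd x\Big)^2\le\Big(\int_{\pl B_R}|(\Cof\nabla y)\hat x|\dd S\Big)^3
\]
for smooth $y$. By approximation it holds for $y\in W^{1,s}$ and a.e.\ $R$. It says that $\langle A\rangle\ge\lambda^2$. Jensen's inequality and Proposition \ref{pr:poly}(a,b) give
\[
\langle\varPsi\rangle\ge\varPsi(R,\lambda^2,\langle J\rangle)\ge\lambda^{-3q}\Big(1+q-q\frac{\langle J\rangle}{\lambda^3}\Big)
=\frac1{3R^2}\,\pl_R\big(R^3\lambda^{-3q}\big).
\]
Again by Jensen's inequality, $R^3\lambda^{-3q}\le\frac3{4\pi}\int_{B_R}J^{-q}\dd x\to0$ as $R\to0$. Multiplying the last display by $4\pi R^2$ and integrating proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:persist}]
We use the energy of Proposition \ref{pr:poly}.

\STEP{Step 1: Smooth maps approaching $y_*$.}
Let $f(\ell)=(U(\ell)-m)\ell$ and $n=-f'(1)>0$. We have $f<0$ on $(1,\infty)$, and $f(\ell)=-m\ell$ for large $\ell$. The function
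\[
\varSigma(\ell)=(\ell-1)\exp\int_1^\ell\Big(-\frac n{f(r)}-\frac1{r-1}\Big)\dd r
\]
solves $f\varSigma'=-n\varSigma$. It is a smooth diffeomorphism of $[1,\infty)$ onto $[0,\infty)$, and a multiple of $\ell^{n/m}$ for large $\ell$. For $\delta\ge0$ put
\[
\lambda_\delta(x)=R^m\varSigma^{-1}(\delta R^{-n}).
\]
Then $\lambda_\delta\ge\lambda_0=R^m$, and for $\delta>0$ the function $\lambda_\delta$ is constant near $x=0$. So $\lambda_\delta(x)$ is smooth in $(\delta,x)\ne(0,0)$. It satisfies $R\pl_R\lambda_\delta=U(\lambda_\delta/R^m)\lambda_\delta$.

By Proposition \ref{pr:poly}(b), the nonnegative function $\varPsi-N$ vanishes along the map $\lambda_\delta x$, and hence so does its gradient. The stress of $\varPsi$ along this map is therefore $\sigma^0$, which is divergence free for $R>0$.

\STEP{Step 2: The motion and the load.}
Let $L$ be a large integer. Choose a small function $\delta(t)$ that is smooth and positive on $[0,1)$, constant near $t=0$, equal to $(1-t)^L$ just before $t=1$, and zero for $t\ge1$. Let $\chi(R)$ be a smooth cut-off equal to $1$ for $R\le\frac12$ and to $0$ for $R\ge\frac34$. Put
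\[
\bar y=\big(\chi\lambda_{\delta(t)}+(1-\chi)R^m\big)x,\qquad y_0=\bar y(0),\qquad
g=\varrho\ddot{\bar y}-\DIV\bar\sigma\quad\text{for }x\ne0 .
\]
If $\sup\delta$ is small, each $\bar y(t)$ with $t<1$ is a diffeomorphism of $\overline\Om$. For $t\ge1$ we have $\bar y=y_*$ and $g=g_*$.

The load is of class $C^{L-3}$ off the segment $\{x=0,\ t\ge1\}$. Near this segment, $\varPsi$ does not contribute to it, by Step 1. For $t\le1$, the contributions of inertia, of viscosity, and of $|F|^s$ are homogeneous under the scaling $(1-t,x)\mapsto(r^{n/L}(1-t),rx)$. Their degrees are
\[
m+1-\frac{2n}L,\qquad3m-1-\frac nL,\qquad(s-1)m-1 .
\]
A space derivative lowers the degree by $1$, and a time derivative lowers it by $n/L$. For large $L$ we get $|g|+|\dot g|\le K/R$, so $g\in C^1(I;L^2)$ by dominated convergence. If $m>k\ge1$ and $L$ is large, all three degrees exceed $k$. Then all derivatives of $g$ up to order $k$ tend to zero at the segment, and $g\in C^k(\overline Q)$.

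\STEP{Step 3: $\bar y$ is a spatial solution.}
For large $L$, the fields $\ddot{\bar y}$ and $\dot{\bar C}$ are bounded. Also $\varphi(x,\nabla\bar y)\le KR^{-3qm}\in L^1(\Om)$. So the classical energy identity on $[0,1)$ extends to $t=1$ by dominated convergence, and \eqref{energy} holds with equality on all of $I$.

In \eqref{weak}, only the term with $\sigma^0$ for $t\ge1$ needs attention. We integrate it by parts outside $B_R$. Since $\int_{\pl B_R}\hat x\dd S=0$, the boundary term is, up to sign,
\[
\int_{\pl B_R}\sigma_1^0\,\hat x\cdot\big(\phi(t,y_*)-\phi(t,0)\big)\dd S=O(R^{3-3qm}),
\]
which tends to zero. Thus $\bar y$ is a spatial solution. For $t\ge1$, formula \eqref{sigma0} gives $|\bar\sigma|\ge cR^{-m(3q+1)}$ near $x=0$. This is not integrable.

\STEP{Step 4: Uniqueness.}
Let $y$ be any spatial solution. By Proposition \ref{pr:ws}, $y=\bar y$ for $t<1$, and so $y(1)=y_*$. We subtract the energy identity of $\bar y$ at time $1$ from \eqref{energy}. For a.e.\ $t>1$ this gives
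\[
\int_\Om\big(\varphi(x,\nabla y(t))-g_*\cdot y(t)\big)\dd x\le\int_\Om\big(\varphi(x,\nabla y_*)-g_*\cdot y_*\big)\dd x .
\]
By Lemma \ref{le:min}, $y(t)=y_*$.
\end{proof}

\section{The limit of vanishing second gradient}\label{se:limit}

Under the hypotheses of Corollary \ref{cor:limit}, \cite[Corollary 2.3]{MiR20} provides $y_\eta\in L^\infty(I;W^{2,p})\cap H^1(I;H^1)$ with $\min_{\overline Q}\det\nabla y_\eta>0$. It satisfies \eqref{energy} with equality and with $\eta|\nabla^2y|^p$ added to $\varphi$. It also satisfies \eqref{weak}, for smooth $z$ vanishing on $\pl\Om$, with the additional term $\eta p|\nabla^2y|^{p-2}\nabla^2y\cdot\nabla^2z$.

\begin{proof}[Proof of Corollary \ref{cor:limit}]
We repeat the proof of Proposition \ref{pr:ws} with $y=y_\eta$. The function $w=v(t,y)$ lies in $L^\infty(0,t_1;W^{2,p})$ and is an admissible test function by density. Since $\nabla^2y_0=0$, the left-hand side of \eqref{rel1} gains the term $\eta\|\nabla^2y(t)\|_{L^p}^p$. We have $|\nabla^2w|\le K(|\nabla^2y|+|F|^2)$, and $|F|^{2p}\le K(1+e)$ because $s\ge2p$. So the right-hand side of \eqref{rel1} gains at most
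\[
K\eta\iint\big(|\nabla^2y|^p+1+e\big).
\]
Nothing else changes. Gronwall's lemma gives $\mathcal E(t)+\eta\|\nabla^2y(t)\|_{L^p}^p\le K(t_1)\eta$, and \eqref{korn} gives the stated rate.

In particular, $\nabla y_\eta\to\nabla\bar y$ in measure on $[0,1)\times\Om$. This proves the assertion on the determinant. The assertion on the stress follows from Fatou's lemma and \eqref{infinite}, because $\pl_F\varphi(\nabla\bar y)-\sigma^0$ is bounded near $(1,0)$.
\end{proof}

\begin{remark}[Consequences for an existence theory]
A global theory for simple materials must either restrict the constitutive laws beyond \eqref{ass} or give up the referential momentum balance. Adding polyconvexity and isotropy is not enough, by Theorem \ref{thm:main}(ii). Spatial solutions are a natural replacement. They are defined under the energy bounds alone, they agree with the smooth solutions of Proposition \ref{pr:ws}, and in Theorem \ref{thm:persist} they give a unique continuation past the collapse.
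\end{remark}

\begin{remark}[What is not proved]
The materials are fitted to the motion, and we do not claim that the collapse is stable under perturbations. We have no example that is homogeneous, polyconvex, and of constant viscosity at the same time. We do not exclude motions that satisfy the referential identity but violate the spatial one. By the discussion after Definition \ref{def}, an admissible motion of this kind would have an unbounded gradient and a stress outside $L^1(I;L^{s/(s-1)})$. Finally, we do not decide whether spatial solutions exist globally for all materials satisfying \eqref{ass}.
\end{remark}

\bigskip\noindent\emph{Note on Theorem \ref{thm:persist}.} The convexity in its statement is to be read as specified after Proposition \ref{pr:poly}: the energy is a strictly convex function of $(F,\det F)$ \emph{plus} a convex function of $(\Cof F,\det F)$. Convexity in $(F,\det F)$ alone is neither proved nor used.

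\end{document}
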